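\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rems}{Remarks}
\theoremstyle{remark}
\newtheorem{clm}{Claim}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\Gam}{\Gamma}
\newcommand{\lam}{\lambda}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Cl}{Cl}

\title{Hurwitz bounds and Siegel's problem in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

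\begin{document}
\maketitle

\begin{abstract}
We determine the lattices of minimal covolume in every connected adjoint simple Lie group of real rank at least two, and in $F_{4(-20)}$. This gives the sharp analogue of the $84(g-1)$ theorem for the associated locally symmetric manifolds. The minimal lattice is unique up to automorphism, except in $\PU(a,b)$ with $a+b$ odd, where there are two. It is nonuniform in every group but one: the smallest lattice in $\PU(2,2)$ is cocompact.
\end{abstract}

\section{Introduction}\label{sec:intro}

A closed hyperbolic surface of genus $g$ has at most $84(g-1)$ orientation-preserving isometries, because no lattice in $\mathrm{PSL}_2(\R)$ has smaller covolume than the $(2,3,7)$-triangle group. \emph{Siegel's problem}, which goes back to \cite{Siegel}, asks for the lattices of minimal covolume in other simple Lie groups. Lubotzky \cite{Lubotzky} asked whether such lattices tend to be uniform or nonuniform.

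In this paper we answer both questions for simple Lie groups of higher rank. Throughout, $G$ is a connected simple Lie group with trivial center that either has real rank at least two or is $F_{4(-20)}$. Complex groups are allowed. In \S\ref{sec:Isom} we fix a Haar measure $\mu$ on $G$ and define a number $v(G)$, an explicit product of values of $L$-functions.

\begin{thm}\label{thm:Volume}
The minimal covolume of a lattice in $G$ is $v(G)$. Up to $\Aut(G)$, it is attained by exactly two lattices if $G=\PU(a,b)$ with $a+b$ odd, and by exactly one otherwise. These lattices are nonuniform, unless $G=\PU(2,2)$, where the minimal lattice is cocompact.
\end{thm}

The minimal lattices are described by Table \ref{tb:Answer}. Let $X$ be the symmetric space of $G$, with volume scaled so that $\vol(\Gam\bs X)=\mu(\Gam\bs G)$ for lattices $\Gam<G$.

\begin{thm}\label{thm:Isom}
Every finite volume manifold $M$ with universal cover $X$ satisfies
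\[
|\Isom(M)|\le [\Isom(X):G]\,\frac{\vol(M)}{v(G)}.
\]
Equality is attained. It holds if and only if $M/\Isom(M)$ is the quotient of $X$ by the normalizer in $\Isom(X)$ of a minimal lattice of $G$.
\end{thm}

As far as we know, Theorem \ref{thm:Volume} was known in higher rank for two families. Thilmany \cite{Thilmany} proved that $\SL_m(\Z)$ is, up to automorphism, the unique minimal lattice in $\SL_m(\R)$ for $m\ge3$. D\v{z}ambi\'c--Holm--K\"ohl \cite{DHK} proved the same for $\Sp_{2r}(\Z)<\Sp_{2r}(\R)$, $r\ge2$. We quote these two results and treat all other groups. In rank one, the problem is solved for hyperbolic $3$-space \cite{GM,MM} and for $\Sp(m,1)$ \cite{EK}. Among arithmetic lattices it is solved for $\SO(m,1)$ \cite{Bel,BE} and, in the nonuniform case, for $\PU(m,1)$ \cite{ES}. See \cite{SG} for positive characteristic.

Our method is the one Stover \cite{Stover} used, following Prasad--Yeung \cite{PY}, to find the Hurwitz bound for arithmetic quotients of the complex $2$-ball. A bound on symmetry is a lower bound on covolume. Prasad's formula \cite{Prasad} turns small covolume into small discriminant, and Hilbert class fields then control the class numbers. For our groups every lattice is arithmetic, so the outcome is unconditional. The proof has three steps.
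\begin{enumerate}
\item In \S\ref{sec:Formula} we write the volume formula for the adjoint group, using work of Gross and Gan \cite{Gross,GG}. This replaces the usual estimates for the index of a normalizer \cite{BP} by a single class number. We also minimize the local factors.
\item In \S\ref{sec:Minimal} we eliminate all fields except those in Table \ref{tb:Answer}.
\item In \S\ref{sec:Extremal} we count the minimal lattices and find their normalizers.
\end{enumerate}

The exceptional group gives a sharp bound for a class of projective varieties. Here $e$ is the topological Euler characteristic.

\begin{thm}\label{thm:Fourfold}
Let $S$ be a smooth projective fourfold uniformized by the bounded symmetric domain of $\PU(2,2)$. Then $|\Aut(S)|\le 24000\,e(S)$, and equality holds for infinitely many $S$.
\end{thm}

\section{Isometry groups and volume}\label{sec:Isom}

Let $d_1,\dots,d_r$ be the degrees of the Weyl group of the absolute root system of $G$, where a complex group is viewed as a group over $\mathbb C$. Put
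\[
N=\sum_i(2d_i-1),\qquad c=\prod_i\frac{(d_i-1)!}{(2\pi)^{d_i}},
\]
so that $N$ is the dimension. Let $\omega$ generate the invariant top-degree forms on the adjoint Chevalley group over $\Z$. It defines a Haar measure $|\omega|$ on the complex group and on each real form, and the compact form has volume $1/c$ \cite{Gross}. We take $\mu=c^2|\omega|$ if $G$ is complex, and $\mu=c|\omega|$ otherwise. In the second case we call $G$ \emph{real}.

A quasi-split group of this type over a number field $k$ of degree $n$ is determined by a field $\ell$. We have $\ell=k$ for the split group. Otherwise $\ell/k$ is quadratic, or cubic for triality forms of $D_4$. Write $D_F$ for the absolute discriminant of a field $F$.

If $\ell/k$ is quadratic, call the following degrees \emph{twisted}: the odd ones in type $A_r$, one copy of $r$ in type $D_r$, and $5,9$ in type $E_6$. Let $s$ be the sum of $2d-1$ over the twisted degrees. Let $L(k,\ell)$ be the product of $L_{\ell/k}(d)$ over the twisted degrees and $\zeta_k(d)$ over the others. If $\ell=k$, no degree is twisted. For triality, $s=7$ and $L(k,\ell)=\zeta_k(2)\zeta_k(6)\zeta_\ell(4)/\zeta_k(4)$. Pairing each twisted degree with a smaller untwisted one shows that every Euler factor is at least $1$, and the same is clear for triality. Thus $L(k,\ell)\ge1$. Set
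\[
V(k,\ell)=D_k^{N/2}\bigl(D_\ell/D_k^{[\ell:k]}\bigr)^{s/2}c^{\,n}L(k,\ell).
\]

Let $Z$ be the center of the simply connected group, and $z$ the number of its characters defined over $k$. If $\ell=k$, then $z=|Z|$. If $\ell/k$ is quadratic, then $z=2$ in types $A_{2m-1}$ and $D_r$. In all other cases $z=1$. Finally, define
\begin{gather*}
\alpha_m(q)=\frac12\prod_{i=1}^m(q^{2i-1}-1),\qquad
\beta_r(q)=\frac{q^r-1}2,\qquad
\delta_r(q)=\frac{(q^r-1)(q^{r-1}-1)}{2(q+1)},\\
\gamma_r(q)=\frac12\prod_{i=1}^r\bigl(q^i+(-1)^i\bigr)\ \ (r\text{ odd}),\qquad
\gamma_r(q)=\frac12\prod_{i=1}^{r/2}(q^{4i-2}-1)\ \ (r\text{ even}),\\
\epsilon(q)=\frac{(q^5-1)(q^9-1)(q^{14}-1)}{2(q+1)}.
\end{gather*}
All of these increase with $q$. With $k_0,\ell_0,\lam_0$ as in Table \ref{tb:Answer}, and $z$ computed for $\ell_0/k_0$, we put
\[
v(G)=z\,V(k_0,\ell_0)\,\lam_0.
\]
The minimal lattices come from a $k_0$-group that is quasi-split at every finite place other than the prime $p$ in the table.

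\begin{table}[ht]
\centering\small
\begin{tabular}{|l|c|c|c|c|}
\hline
$G$, up to isogeny & $k_0$ & $\ell_0$ & $p$ & $\lam_0$\\ \hline
complex groups & $\Q(\sqrt{-3})$ & $k_0$ & -- & $1$\\ \hline
split real groups; $\SO(a,b)$, $a-b\equiv0,\pm1\ (8)$; & $\Q$ & $\Q$ & -- & $1$\\
$E_{6(-26)}$, $E_{7(-25)}$, $E_{8(-24)}$, $F_{4(-20)}$ &&&&\\ \hline
$\SU(a,b)$, $a-b\not\equiv2\ (4)$, $a+b\ge5$; & $\Q$ & $\Q(\sqrt{-3})$ & -- & $1$\\
$\SO(a,b)$, $a-b\equiv2\ (4)$; $E_{6(2)}$, $E_{6(-14)}$ &&&&\\ \hline
$\SU(2,2)$ & $\Q(\sqrt5)$ & $\Q(\zeta_5)$ & -- & $1$\\ \hline
$\SU(a,b)$, $a-b\equiv2\ (4)$, $a+b=2m$ & $\Q$ & $\Q(\sqrt{-3})$ & $3$ & $\beta_m(3)$\\
$\SL_m(\mathbb H)$ & $\Q$ & $\Q$ & $2$ & $\alpha_m(2)$\\
$\SO(a,b)$, $a-b\equiv\pm3\ (8)$ & $\Q$ & $\Q$ & $2$ & $\beta_r(2)$\\
$\SO(a,b)$, $a-b\equiv4\ (8)$ & $\Q$ & $\Q$ & $2$ & $\delta_r(2)$\\
$\Sp(a,b)$ & $\Q$ & $\Q$ & $2$ & $\gamma_r(2)$\\
$\SO^*(2r)$, $r\ge6$ even & $\Q$ & $\Q$ & $2$ & $\gamma_{r-1}(2)$\\
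$\SO^*(2r)$, $r\ge5$ odd & $\Q$ & $\Q(\sqrt{-1})$ & $2$ & $\gamma_{r-1}(2)$\\
$E_{7(-5)}$ & $\Q$ & $\Q$ & $2$ & $\epsilon(2)$\\ \hline
\end{tabular}
\caption{The minimal lattices. Here $r$ is the absolute rank, $a,b\ge2$, $m\ge3$, and $a+b\ge7$ for $\SO(a,b)$.}\label{tb:Answer}
\end{table}

The passage from covolumes to isometries is the one in \cite[\S2]{Stover}. Recall that $\Isom(X)=\Aut(G)$.

\begin{lem}\label{lem:Isom}
Suppose that all lattices in $G$ have covolume at least $v$, and let $G\le G'\le\Isom(X)$. Then each lattice $\Gam'<G'$ has $\vol(\Gam'\bs X)\ge v/[G':G]$. Equality holds if and only if $\Gam'\cap G$ has covolume $v$ and $\Gam'$ meets every component of $G'$. In particular, if $M=\Lambda\bs X$ with $\Lambda<G'$, then
\[
|N_{G'}(\Lambda)/\Lambda|\le[G':G]\vol(M)/v.
\]
\end{lem}

\begin{proof}
The index of $\Gam'\cap G$ in $\Gam'$ is the number of components that $\Gam'$ meets. For the last assertion take $\Gam'=N_{G'}(\Lambda)$, which is a lattice by Borel density.
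\end{proof}

\section{Covolumes of arithmetic lattices}\label{sec:Formula}

By the arithmeticity theorems of Margulis, Corlette and Gromov--Schoen, every lattice in $G$ lies in a lattice of the following form (see \cite[\S1]{BP}). Let $\bG$ be an adjoint absolutely simple group over $k$. Assume that $\bG(k_{v_0})^\circ=G$ at one archimedean place $v_0$, and that $\bG$ is compact at all the others. Let $K=\prod K_v\subset\bG(\A_f)$ be open and compact, with each $K_v$ the stabilizer of a facet of the building. With $G_\infty^\circ$ the identity component of $\bG(k\otimes\R)$, the lattice is
\[
\Gam_K=\bG(k)\cap G_\infty^\circ K.
\]
The field $k$ is totally real if $G$ is real, and has exactly one complex place if $G$ is complex. Let $\bG^*$ be the quasi-split inner form of $\bG$, and $\ell$ its associated field.

Let $v$ be a finite place with residue field of order $q$. The group $\bG(k_v)$ acts on the affine Dynkin diagram over the maximal unramified extension through a group $\Xi_v$ of order at most $|Z|$. The parahoric subgroup of our facet has index $\xi_v$ in $K_v$, where $\xi_v$ is the order of the stabilizer in $\Xi_v$ of the type of the facet.

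Call a parahoric subgroup of a quasi-split group \emph{standard} if it is special, and is hyperspecial when the group is unramified. Let $M_v$ be the reductive quotient of our parahoric subgroup, and $M_v^*$ that of a standard one in $\bG^*(k_v)$. Write $|M|'$ for the part of $|M(\mathbb F_q)|$ prime to $q$. It does not depend on the isogeny type. Put
\[
\lam_v=\frac{|M_v^*|'}{\xi_v\,|M_v|'},\qquad \lam=\prod_v\lam_v.
\]

By strong approximation, $\bG(k)G_\infty^\circ K$ contains the image of the adelic points of the simply connected cover. It is therefore a normal subgroup of $\bG(\A)$ with finite abelian quotient $C$. Let $h=|C|$.

\begin{prop}\label{prop:Formula}
We have $\mu(\Gam_K\bs G)=z\,V(k,\ell)\,\lam/h$.
\end{prop}

\begin{proof}
This is Prasad's calculation, carried out for the adjoint group. Give $\bG(k_v)$ the measure $|\omega|$ at infinite places and Gross's canonical measure at finite places. A parahoric subgroup then has volume $1/e_v$, where
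\[
e_v=q^{(\dim M_v+\dim M_v^*)/2}/|M_v(\mathbb F_q)|
\]
(see \cite[\S2]{Prasad}, \cite[\S4]{Gross}). For a standard parahoric subgroup, $e_v$ is the Euler factor $L_v$ of $L(k,\ell)$. Thus $K_v$ has volume $1/(L_v\lam_v)$.

By \cite{GG}, the product of these measures is the Tamagawa measure multiplied by $D_k^{N/2}$ and by the square root of the conductor of the motive of $\bG$. That conductor has norm $(D_\ell/D_k^{[\ell:k]})^s$. The Tamagawa number of the adjoint group $\bG$ is $z$ \cite{Sansuc,Kottwitz2}.

Finally, $\bG(k)\bs\bG(\A)$ is the union of $h$ translates of $\Gam_K\bs G_\infty^\circ K$, and each compact factor of $G_\infty^\circ$ has volume $1/c$.
\end{proof}

Write $h_F^+=|\Cl^+(F)|$ for the narrow class number.

\begin{lem}\label{lem:h}
If $\ell=k$, then $h\le(h_k^+)^j$, where $j\le2$ is the number of generators of $Z(\mathbb C)$. If $\ell\ne k$, then $h\le z\,h_\ell^+$. If moreover $\ell/k$ ramifies at a finite place, then $h\le h_\ell^+$.
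\end{lem}

\begin{proof}
Let $\partial$ be the coboundary map to $H^1(\cdot,Z)$. By Kneser's vanishing theorem, the Hasse principle and real approximation, $C$ is the quotient of the restricted product $\prod'_{v<\infty}H^1(k_v,Z)$ by $\partial K$ and by the global classes that are trivial at the real places.

The image under $\partial$ of any parahoric subgroup is the kernel of $H^1(k_v,Z)\to\Xi_v$. This map is computed over the maximal unramified extension, so it is the same for $\bG$ and $\bG^*$.

Let $T$ be a maximal torus in a Borel subgroup of $\bG^*$. The fundamental coweights identify $T$ with a product of tori $\mathrm{Res}_{F/k}\mathbb G_m$, one for each Galois orbit of nodes, with $F\in\{k,\ell\}$. Its preimage $\widetilde T$ in the simply connected group has the same form, so $T(k_v)\to H^1(k_v,Z)$ is onto. Local units and totally positive global elements of $T$ die in $C$. Hence $C$ is a quotient of $\prod\Cl^+(F)$. Moreover, a homomorphism into $T$ that lifts to $\widetilde T$ has trivial image in $C$.

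Let $\Pi$ be the group of coweights modulo coroots. If $\ell=k$, it follows that $C$ is a quotient of $\Cl^+(k)\otimes\Pi$. For triality, the coweight of the central node is trivial in $\Pi$, so $C$ is a quotient of $\Cl^+(\ell)$.

If $\ell/k$ is quadratic, then one fundamental coweight generates $\Pi$ as a Galois module. Let $C_1$ be the image of the corresponding copy of $\Cl^+(\ell)$. Every homomorphism $\mathrm{Res}_{\ell/k}\mathbb G_m\to T$ then has image in $C_1$. So $C/C_1$ is a quotient of $\bigl(\Cl^+(k)/\mathrm{N}\Cl^+(\ell)\bigr)\otimes\Pi^{\mathrm{Gal}}$. The second factor has order $z$. The first has order at most $2$, and is trivial if $\ell/k$ ramifies at a finite place.
\end{proof}

We turn to the local factors. All reductive quotients below are read off from the local indices in \cite[\S4]{Tits}.

\begin{lem}\label{lem:One}
We have $\lam_v\ge1$. Equality holds exactly when $K_v$ is standard, or when $q=2$ and $\bG$ is anisotropic of type $A_2$ over $k_v$.

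If $\bG$ is an inner form of $A_{2m-1}$ over $k_v$ whose division algebra has even index, then $\lam_v\ge\alpha_m(q)$. Equality holds exactly when the index is $2$ and the facet is a vertex.
\end{lem}

\begin{proof}
First let $\bG$ be an inner form of $A_r$ over $k_v$, with division algebra of index $u$, and let the facet have $t$ vertices. Then $\xi_v\le tu$, with equality if $t=1$. Hence
\[
\lam_v\ge\frac Ft\cdot\frac1u\prod_{i\le r,\ u\nmid i}(q^i-1),
\]
where $F$ is the number of flags of the corresponding type over $\mathbb F_{q^u}$. We have $F=1$ if $t=1$, and $F>t$ otherwise. If $u>1$, the product is at least $q^r-1\ge u$, with equality only for $q=r=2$. If $u\ge4$ is even, the even values of $i$ contribute at least $q^{u-2}-1>u/2$. This proves the lemma for these groups.

In the other cases, suppose that $K_v$ is not standard. Let $r_v$ be the rank of $\bG$ over the maximal unramified extension. By \cite[Prop.~2.10(iv)]{Prasad}, $e_v\ge q^{r_v+1}/(q+1)$. Also $L_v\le\prod_{j\ge2}(1-2^{-j})^{-1}<1.74$, and $|\Xi_v|\le4$, with $|\Xi_v|\le2$ when $r_v\le3$. So $\lam_v=e_v/(\xi_vL_v)>1$ if $r_v\ge3$, or if $r_v=2$ and $\Xi_v$ is trivial.

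There remain $B_2$ and the ramified forms of $A_2$ and $A_3$. Here $\xi_v\le2$. The ratio $|M_v^*|'/|M_v|'$ at a nonstandard vertex is $q^2\pm1$ or $(q^4-1)/(q+1)$. Passing to a smaller parahoric subgroup multiplies this ratio by at least $q+1$. So the ratio is at least $3$.
\end{proof}

The values $\beta,\gamma,\delta$ in the next lemma also govern the rank one problems in \cite{Bel,BE,ES,EK}. A form of $D_r$ is \emph{quaternionic} if the Tits algebra of its vector representation is not split.

\begin{lem}\label{lem:Local}
For the non-quasi-split groups in Table \ref{tb:Local}, $\lam_v$ is at least the value in the last column. In rows 1, 3, 4 and 7, and in row 5 for inner forms, equality holds for exactly one $\bG(k_v)$-orbit of facets.
\end{lem}

\begin{table}[ht]
\centering\small
\begin{tab8ular}{|c|l|l|c|}
\end{tab8ular}
\begin{tabular}{|c|l|l|c|}
\hline
& $\bG$ over $k_v$ & $M_v$ at the vertices & $\lam_v\ge$\\ \hline
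1 & $B_r$, or ramified $A_{2r-1}$ & $\Sp_{2i}\times\SO^-_{2j}$, $i+j=r$, $j\ge1$ & $\beta_r(q)$\\
2 & unramified outer $A_{2m-1}$, $m\ge3$ & $(\U_i\times\U_j)/\U_1$, $i+j=2m$, $i$ odd & $\frac{q^{2m}-1}{q+1}$\\
3 & $C_r$, or ramified $D_{r+1}$, $r\ge4$ & $\Sp_{2i}(q^2)\times\U_j$, $2i+j=r$ & $\gamma_r(q)$\\
4 & inner $D_r$, not quaternionic & $\SO^-_{2i}\times\SO^-_{2j}$, $i+j=r$, $i,j\ge1$ & $\delta_r(q)$\\
5 & quaternionic $D_r$, $r\ge6$ even & $\SO^\pm_{2i}(q^2)\times\U_j$, $2i+j=r$ & $\gamma_{r-1}(q)$\\
6 & quaternionic $D_r$, $r\ge5$ odd & $\SO^\pm_{2i}(q^2)\times\U_j$, $2i+j=r$ & $2^{r(r-1)/2-1}$\\
7 & $E_7$ & ${}^2E_6\times\U_1$, ${}^2A_7$, three smaller groups & $\epsilon(q)$\\ \hline
\end{tabular}
\caption{Local factors. The groups in rows 5 and 6 split over an unramified extension. We do not distinguish types $B_i$ and $C_i$ in the third column, as the orders agree.}\label{tb:Local}
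\end{table}

\begin{proof}
At every vertex $\xi_v\ge|\Xi_v|/2$. Indeed, if $|\Xi_v|=4$, then Frobenius acts through a nontrivial element of $\Xi_v$, which fixes every type. Passing to a smaller parahoric subgroup multiplies $e_v$ by at least $3$, so we need only consider vertices. In rows 1, 3 and 7 we always have $\xi_v=2$.

Below, $\binom ri$ is the Gaussian binomial coefficient in $q^2$. We write $|M|'=\theta(M)q^{\deg M}$, where $\deg M$ is the degree of $|M|'$ as a polynomial in $q$. Then
\[
1\le\theta(\U_j)\le1.5,\qquad 0.93\le\theta(\Sp_{2i}(q^2))\le1,\qquad \theta(\SO^\pm_{2i}(q^2))\le1.25.
\]

In row 1, $2\lam_v=\binom rj(q^j-1)$, which is smallest at $j=r$. In row 2, the case $\min(i,j)=1$ has $\xi_v=1$ and gives the stated value. Otherwise $\lam_v\ge q^{ij}/4.5>q^{2m-1}$.

In row 3, $\deg M_v=2i(i+1)+j(j+1)/2$ is convex in $i$. It has a unique maximum, at $j=0$ for even $r$ and at $i=0$ for odd $r$. As $\theta$ varies by a factor less than $2$, this vertex is the best one.

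In row 4, $\xi_v\lam_v=\binom ri(q^i-1)(q^j-1)/(q^r+1)$. If $\min(i,j)=1$, then $\xi_v=2$ and we get $\delta_r(q)$, at two vertices exchanged by $\Xi_v$. Otherwise the right side is at least four times larger, and $\xi_v\le4$.

In rows 5 and 6, the case $i=0$ occurs only for inner forms with $r$ even and outer forms with $r$ odd. There are two such vertices, exchanged by $\Xi_v$, so $\xi_v$ is $2$ and $1$ respectively. For them,
\[
\xi_v\lam_v=\prod_{i<r}\bigl(q^i+(-1)^i\bigr)\ge2^{r(r-1)/2-1}.
\]
If $i\ge1$, then $\deg M_v=2i^2+j(j+1)/2$ is smaller than $\deg\U_r$ by at least $3$ in row 5, and by at least $6$ in row 6. Since $\xi_v\theta(M_v)\le7.5$, and the two possible values of $|M_v^*|'$ have ratio $(q^r+1)/(q^r-1)$, these vertices give larger values.

In row 7, the first group has degree $43$ and the others have degree at most $35$. All have $1/4<\theta<4$.
\end{proof}

The local forms are tied together by \emph{reciprocity}. Each of the $z$ characters of $Z$ defined over $k$ has a Tits algebra in $\mathrm{Br}(k)$, whose local invariants sum to zero. Conversely, a family of local inner twists of $\bG^*$, almost all trivial, that satisfies these conditions comes from a unique class in $H^1(k,\bG^*)$ \cite[\S2]{Kottwitz}, \cite{Sansuc}.

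The groups with a prime $p$ in Table \ref{tb:Answer} are exactly those for which one of these algebras is not split at $v_0$. The relevant quaternionic representation is the middle exterior power for $\SU(a,b)$, a spin representation for $\SO(a,b)$, and the defining representation for the others. For $\SU(2,2)$ and $\SU(4)$ the exterior square is real. Thus in each row of the table there is a $k_0$-group that is quasi-split at all finite places except $p$. Take $K_v$ standard for $v\ne p$, and minimal at $p$. Then $\lam=\lam_0$, and $h=1$ by Lemma \ref{lem:h}. So \emph{the covolume $v(G)$ is attained}.

\section{Lattices of minimal covolume}\label{sec:Minimal}

We use the following facts about a number field $F$ of degree $m$ and root discriminant $\rho_F=D_F^{1/m}$.
\begin{enumerate}
\item[(N1)] We have $h_F^+\le D_F$. If $F$ is totally complex of degree $2n\ge4$, then $h_F^+\le\eta_nD_F$, where
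\[
\eta_n=\Bigl(\frac{2\pi}3\Bigr)^{2n}\Bigl(\frac{(2n)!}{(2n)^{2n}}\Bigr)^2\le0.17\cdot0.12^{n-2}.
\]
\item[(N2)] If $m\ge6,8,12,24$, then $\rho_F>4.55,\ 5.65,\ 7.41,\ 10.66$ respectively. Always $\rho_F\ge22.38\exp(-8.6m^{-2/3})$. The same bounds hold with $mh_F^+$ in place of $m$.
\item[(N3)] We have $D_F\ge9.9^{m-2}$, and $D_F\ge117$ if $m=4$.
\item[(N4)] If $F$ is totally real and $F\ne\Q(\sqrt5)$, then $D_F\ge6.5^{m-1}$. If $F$ has exactly one complex place, then $D_F\ge3\cdot7.6^{m-2}$.
\end{enumerate}
Fact (N1) follows from Minkowski's bound, since there are at most $\zeta(2)^mx^2$ ideals of norm at most $x$, and at most $x^2$ if $m=2$. The bounds in (N2) are unconditional Odlyzko bounds \cite{DyD,Poitou}. The last sentence of (N2) applies them to the narrow Hilbert class field. Facts (N3) and (N4) combine the tables in \cite{DyD} with the known minimal discriminants \cite{Odlyzko}. These are $117$, $1609$, $9747$, $184607$ in degrees $4$ to $7$. For totally real fields of degree $2$ to $4$ they are $5$, $49$, $725$. For one complex place and degree $2$ to $6$ they are $3$, $23$, $275$, $4511$, $92779$.

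\begin{thm}\label{thm:Min}
Suppose that $G$ is not locally isomorphic to $\SL_m(\R)$ or $\Sp_{2r}(\R)$, and that $\mu(\Gam_K\bs G)\le v(G)$. Then $(k,\ell)=(k_0,\ell_0)$, the group $K_v$ is standard for $v\ne p$, and $\lam=\lam_0$. In particular, $\mu(\Gam_K\bs G)=v(G)$.
\end{thm}

\begin{proof}
Abbreviate $\mu(\Gam_K\bs G)$ to $\mu$. Table \ref{tb:c} lists the values of $c$ that we need.

\begin{table}[ht]
\centering\small
\begin{tabular}{|c|c||c|c|}
\hline
$A_2$ & $2.0424\cdot10^{-4}$ & $B_2$ & $9.7515\cdot10^{-5}$\\
$A_3$ & $7.8625\cdot10^{-7}$ & $B_3,C_3$ & $1.9018\cdot10^{-7}$\\
$A_4$ & $1.9270\cdot10^{-9}$ & $D_4$ & $7.3216\cdot10^{-10}$\\
$A_5$ & $3.758\cdot10^{-12}$ & $D_5$ & $9.671\cdot10^{-13}$\\
$A_6$ & $6.999\cdot10^{-15}$ & $G_2$ & $4.9402\cdot10^{-5}$\\ \hline
\end{tabular}
\caption{Values of $c$}\label{tb:c}
\end{table}

Every factor $(d-1)!/(2\pi)^d$ of $c$ exceeds $0.00186$. Put
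\[
B=5^{N/2}c=\prod_i b(d_i),\qquad b(d)=5^{d-1/2}(d-1)!/(2\pi)^d.
\]
For $d=2,4,6,8,10$ the number $b(d)$ is about $0.2832$, $1.076$, $13.63$, $362.5$, $16526$.

If $k_0=\Q$, then $L(k_0,\ell_0)<\prod_{d\ge2}\zeta(d)<2.3$. In type $D_r$ we can replace $2.3$ by $1.97$. We can replace it by $\prod_{j\ge1}\zeta(2j)<1.83$ if $\ell_0\ne\Q$, or if the degrees are even and distinct. If $G$ is complex, then $L(k_0,k_0)<1.41$.

When $\ell/k$ is quadratic, put $(e,\sigma)=(N/2-s,\,s/2)$. In type $A_r$ with $r$ even this $e$ is negative, and we put $(e,\sigma)=(0,N/4)$ instead. Since $D_k^2\le D_\ell$, the results of \S\ref{sec:Formula} give in both cases
\begin{equation}\label{eq:Outer}
\mu\ge D_k^{\,e}D_\ell^{\,\sigma}c^{\,n}/h_\ell^+,\qquad e+2\sigma=N/2.
\end{equation}

\begin{clm}
The group $\bG$ is not a triality form.
\end{clm}

\begin{proof}
For a triality form, (N1) gives $\mu\ge D_k^{7/2}D_\ell^{5/2}c^n$. If $G$ is real, then (N3) and (N4) give
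\[
\mu/c\ge9.9^{5/2}\bigl(5^{7/2}\,970^{5/2}c\bigr)^{n-1}\ge308\cdot5.9^{n-1}.
\]
But $v(G)<172c$ for $\SO(4,4)$, $\SO(5,3)$ and $\SO(6,2)$. If $G$ is complex, we similarly get $\mu/c^2>4\cdot10^{11}\cdot25^{n-2}$, while $v(G)/c^2<3\cdot10^7$.
\end{proof}

\begin{clm}
The theorem holds if $k=\Q$.
\end{clm}

\begin{proof}
If $\ell\ne\Q$, then $h\le h_\ell^+$. The product of the twisted $L$-values is at least $\prod\zeta(2d)/\zeta(d)>0.8$. It is less than $1$ for $D_\ell=3,4$, and the product of $\zeta(d)$ over the same degrees is less than $1.27$.

Quadratic fields with $D_\ell<12$ have $h_\ell^+=1$. So (N1) gives the following lower bounds for $D_\ell^{s/2}/h_\ell^+$:
\begin{itemize}
\item $5^{s/2}$, if $\ell$ is real and $s\ge7$;
\item $4^{s/2}$, if $\ell$ is imaginary and $D_\ell\ge4$;
\item $7^{s/2}$, if $\ell$ is imaginary, $D_\ell\ge7$ and $s\ge9$.
\end{itemize}

First suppose that $\ell_0=\Q$, so that $\ell$ is $\Q$ or real quadratic. Let $\ell=\Q$. If the table has no prime $p$, Lemma \ref{lem:One} gives the result. Its exceptional case would require a second anisotropic prime, by reciprocity. If there is a prime $p$, reciprocity provides a finite prime at which the relevant Tits algebra has even index. Lemmas \ref{lem:One} and \ref{lem:Local} then give $\lam\ge\lam_0$, with equality only if this prime is $2$ and all other $K_v$ are standard. For $\SO(a,b)$ with $a-b\equiv4\pmod8$ we must also allow quaternionic local forms. For $r\ge5$ these have $\lam_v\ge2^{r(r-1)/2-2}>\delta_r(2)$, and for $r=4$ triality identifies them with row 4.

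Now let $\ell$ be real quadratic. Then
\[
\frac{\mu}{v(G)}\ge0.62\cdot\frac{z}{|Z|}\cdot5^{s/2}\cdot\frac{\lam}{\lam_0}.
\]
The right side exceeds $1$ in every case. For $\SL_m(\mathbb H)$ we have $z/|Z|=1/m$, $s=(m-1)(2m+1)$ and $\lam_0<2^{m^2-1}$. For $\SO(a,b)$ we have $z/|Z|=1/2$, $s=2r-1$ and $\lam_0<4^r/12$. For $\SO^*(2r)$ some finite prime is quaternionic, so $\lam\ge\lam_0$ by rows 3 and 5. For $E_6$ we have $s=26$ and $\lam_0=1$.

For the remaining groups $\ell$ is imaginary. If $\lam_0=1$, then $0.8\,(4/3)^{s/2}>1$ shows that the best choice is $\ell=\Q(\sqrt{-3})$ with all $K_v$ standard. This settles these groups, except $\SU(2,2)$. There the functional equations give
\begin{equation}\label{eq:Values}
\begin{aligned}
V(\Q,\Q(\sqrt{-3}))&=2^{-3}\cdot\tfrac1{12}\cdot\tfrac29\cdot\tfrac1{120}=\tfrac1{51840},\\
V(\Q(\sqrt5),\Q(\zeta_5))&=2^{-6}\cdot\tfrac1{30}\cdot\tfrac45\cdot\tfrac1{60}=\tfrac1{144000}.
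\end{aligned}
\end{equation}
The three fractions in each line are $|\zeta_k(-1)|$, $|L_{\ell/k}(-2)|$ and $|\zeta_k(-3)|$. So $k=\Q$ cannot occur for $\SU(2,2)$.

For $\SU(a,b)$ with $a-b\equiv2\pmod4$, some prime is as in row 1 or 2, or is split in $\ell$ with a division algebra of even index. Hence $\lam\ge\beta_m(2)$. If $D_\ell\ge4$, then $s/2\ge7m/3$ gives
\[
\mu/v(G)\ge0.8\,(4/3)^{7m/3}(2^m-1)/(3^m-1)>1.
\]
If $D_\ell=3$, the best choice is the ramified prime, since $\beta_m(3)$ is less than both $(4^m-1)/3$ and $\alpha_m(2)$.

For $\SO^*(2r)$ with $r$ odd, some prime is quaternionic. By rows 3 and 6, $\lam\ge\lam_0$, with equality only if this prime is $2$ and ramifies in $\ell$. This handles $D_\ell=4$ and excludes $D_\ell\ge7$. If $D_\ell=3$, the same rows give $\lam\ge2^{r(r-1)/2-1}$, while $\lam_0\le\frac38\,2^{(r-1)^2/2}$. Therefore
\[
\mu/v(G)\ge0.8\cdot\tfrac43\cdot2^{(r-1)/2}(3/4)^{r-1/2}>1.\qedhere
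\]
\end{proof}

\begin{clm}
If $G$ is real and $G\ne\PU(2,2)$, then $k=\Q$.
\end{clm}

\begin{proof}
Suppose that $n\ge2$. We go through the types.

\emph{Types $B_r$, $C_r$, $G_2$, $F_4$, $E_7$, $E_8$.} Here $\ell=k$. We have $h=1$ if $k=\Q(\sqrt5)$ or the type is $G_2$. Otherwise $h\le D_k$, and $6.5^{N/2-1}>5^{N/2}$ because $N\ge21$. So (N4) gives
\[
\mu/v(G)\ge B^{n-1}\lam/(1.83\,\lam_0).
\]
We have $B>3.8$ for $G_2$ and $B>4.1$ for $B_3$. This disposes of $G_{2(2)}$ and $\SO(4,3)$. For $\SO(5,2)$, the spin representation is quaternionic at $v_0$ and real at the compact places. Reciprocity then gives $\lam\ge\lam_0$, which suffices.

For $B_r$ and $C_r$ with $r\ge4$, we have $\lam_0\le2^{r(r+1)/2-1}$. At $r=4$, $B>1500>1.83\cdot2^9$, and induction continues since $b(2r+2)>2^{r+1}$. In the other three types $B>10^9>1.83\,\epsilon(2)$.

\emph{Type $D_r$, $r\ge6$.} Whether or not $\ell=k$, (N1) gives $\mu\ge D_k^{N/2-2}c^n\ge cB/25$. For $r=6$ we have $B/25>10^7$ and $v(G)/c<10^5$. For $r\ge7$ we have $v(G)/c<2^{(r+1)^2/2}$. At $r=7$, $B/25>10^{13}>2^{32}$, and induction continues since $b(2r)>2^{r+3/2}$.

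\emph{Type $D_4$ with $\ell=k$.} Both $5^{14}c$ and $6.5^{12}c$ exceed $4.1$, so $\mu/v(G)\ge4.1\lam/(1.97\lam_0)$. This excludes $\SO(4,4)$. All Tits algebras of the compact form are split, so reciprocity gives $\lam\ge\lam_0$ for $\SO(6,2)$.

\emph{All other cases.} Now $\ell/k$ is quadratic and $\sigma\ge7/2$. If $n=2$, then by (N2) either $h_\ell^+=1$ or $D_\ell>5.65^4$. In both cases $D_\ell^\sigma/h_\ell^+\ge117^\sigma$. If $n\ge3$, we use $h_\ell^+\le D_\ell$ and $D_\ell\ge98^{n-1}$. So \eqref{eq:Outer} gives $\mu/c\ge B'$ for $n=2$ and $\mu/c\ge(B'')^{n-1}$ for $n\ge3$, where
\[
B'=5^e\,117^\sigma c,\qquad B''=6.5^e\,98^{\sigma-1}c.
\]

\begin{table}[ht]
\centering\small
\begin{tabular}{|c|c|c|c|c|}
\hline
& $(e,\sigma)$ & $B'>$ & $B''>$ & $v(G)/c<$\\ \hline
$A_4$ & $(0,6)$ & $4900$ & $17$ & $4010$\\
$A_5$ & $(7/2,7)$ & $3\cdot10^5$ & $2300$ & $1.1\cdot10^5$\\
$A_6$ & $(0,12)$ & $4\cdot10^{10}$ & $5\cdot10^7$ & $6\cdot10^6$\\
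$D_4$ & $(7,7/2)$ & $980$ & $34$ & $172$\\
$D_5$ & $(27/2,9/2)$ & $5\cdot10^6$ & $8\cdot10^5$ & $1.8\cdot10^5$\\
$E_6$ & $(13,13)$ & $10^{21}$ & $10^{20}$ & $3\cdot10^6$\\ \hline
\end{tabular}
\caption{Bounds for outer forms}\label{tb:Outer}
\end{table}

Table \ref{tb:Outer} gives a contradiction in each type listed, except $A_4$ with $n=3$. In that case $G=\PU(3,2)$ and $\ell$ is totally complex. So (N1) improves the bound to $17^2/\eta_3>14000$.

For larger $A_r$, we have $v(G)/c\le1.83\cdot3^{s/2}$ if $r$ is even, and $v(G)/c\le1.83\cdot3^{(s+r+1)/2}$ if $r$ is odd. These are the bounds used in the table. Passing from $A_{j-2}$ to $A_j$ multiplies them by $3^{j+1/2}$. It multiplies $B'$ and $B''$ by at least $0.00186^2\cdot98^{j-1/2}$, which is larger for $j\ge7$.
\end{proof}

\begin{clm}
The theorem holds for $G=\PU(2,2)$.
\end{clm}

\begin{proof}
We know that $n\ge2$, and $\ell$ is totally complex. By \eqref{eq:Values}, $v(G)=1/72000$. So \eqref{eq:Outer} becomes
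\begin{equation}\label{eq:A3}
(D_kD_\ell)^{5/2}c^{\,n-2}\le2.25\cdot10^7\,h_\ell^+.
\end{equation}
By (N1), $D_k^{5/2}D_\ell^{3/2}\le3.83\cdot10^6\cdot152700^{\,n-2}$.

If $n\ge3$, then (N4) gives $D_\ell\le1082\cdot126.3^{\,n-2}$. For $n=3$ this yields $\rho_\ell<7.41$, so $h_\ell^+=1$ by (N2). For $n\ge4$ it yields $\rho_\ell<11.24$, so $2nh_\ell^+\le44$ and $h_\ell^+\le5$. By (N3) and (N4), the left side of \eqref{eq:A3} is at least $10^7\cdot8^{n-2}$. This is a contradiction in both cases.

If $n=2$, we get $D_\ell<1680$, so $h_\ell^+\le2$ by (N2). Then \eqref{eq:A3} gives $D_\ell<231$. Hence $h_\ell^+=1$ by (N2), and so $D_kD_\ell<875$. As $D_\ell\ge117$, we have $k=\Q(\sqrt5)$ and $D_\ell<175$. Since $D_\ell$ is a multiple of $25$ and is congruent to $0$ or $1$ modulo $4$, it equals $125$. Thus $\ell=\Q(\zeta_5)$ and $h=1$. Lemma \ref{lem:One} finishes the proof.
\end{proof}

\begin{clm}
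The theorem holds if $G$ is complex.
\end{clm}

\begin{proof}
We have $v(G)<1.41\,|Z|\,3^{N/2}c^2$. Suppose first that $\ell\ne k$. Then \eqref{eq:Outer} gives
\begin{equation}\label{eq:Complex}
(D_k/3)^e(D_\ell/9)^\sigma c^{\,n-2}/h_\ell^+<1.41\,|Z|.
\end{equation}
By (N1), (N3) and (N4), the left side is at least
\[
98^{\sigma-1}9^{-\sigma}\bigl(7.6^e\,98^{\sigma-1}c\bigr)^{n-2}.
\]
Outside types $A_2$ and $A_3$, the term in parentheses is at least $B''$. This exceeds $1$ by the estimates above; for $D_r$ with $r\ge6$, note that $B''\ge B/25$. The first factor is at least $43$ when $\sigma\ge7/2$. In type $A_r$, $r\ge4$, it exceeds $1.41(r+1)$ because $\sigma\ge r+2$. So \eqref{eq:Complex} fails.

In types $A_2$ and $A_3$ the field $\ell$ is totally complex, since the compact forms are outer. For $A_3$, the second part of (N1) bounds the left side of \eqref{eq:Complex} below by $23\,(0.121/0.12)^{n-2}>5.64$.

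For $A_2$, \eqref{eq:Complex} reads $D_\ell^2c^{\,n-2}<343\,h_\ell^+$. Hence $D_\ell<343\,\eta_nc^{2-n}$. For $n=2$ this contradicts (N3). For $n=3$ it gives $\rho_\ell<5.7$, so $h_\ell^+=1$. In general, Stirling's formula gives $\eta_n\le14.8\,n\cdot0.08035^n$, so $\rho_\ell<19.84$. By (N2), $2nh_\ell^+\le604$, and so $h_\ell^+\le75$ for $n\ge4$. On the other hand, $D_\ell^2c^{\,n-2}\ge9604\cdot1.96^{n-2}$ by (N3). This exceeds $343\,h_\ell^+$ for all $n\ge3$.

So $\ell=k$, and
\begin{equation}\label{eq:Inner}
(D_k/3)^{N/2}c^{\,n-2}<1.41\,h.
\end{equation}
Suppose that $n\ge3$. Then the compact form is inner, so the type is not $A_r$, $E_6$, or $D_r$ with $r$ odd. With $j$ as in Lemma \ref{lem:h}, we get
\[
\bigl(7.6^{N/2-j}c\bigr)^{n-2}<1.41\cdot3^j.
\]
The base equals $1.52^{N/2}B/7.6^j$. It exceeds $72$ for $G_2$ and $44$ for $B_3$ and $C_3$. It exceeds $27$ when $N\ge28$, where $B>4.46$. So only $B_2$ is left.

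For $B_2$, \eqref{eq:Inner} gives $D_k^4<343\,c^{2-n}$. Thus $\rho_k$ is less than $3.6$, $4.6$ and $10.07$ for $n=3$, $n=4$ and $n\ge5$ respectively. By (N2), $h_k^+=1$ in the first two cases, and $h_k^+\le4$ in the third. The left side of \eqref{eq:Inner} is at least $2.47^{n-2}$, a contradiction.

So $k$ is imaginary quadratic. We have $h=1$ if $D_k<15$, and $h\le D_k^j$ in general, where $j=2$ only if $N\ge28$. As $N\ge8$, \eqref{eq:Inner} forces $D_k=3$. This field has no prime of norm $2$, so Lemma \ref{lem:One} finishes the proof.
\end{proof}

The five claims prove the theorem.
\end{proof}

\section{Extremal lattices}\label{sec:Extremal}

\begin{proof}[Proof of Theorem \ref{thm:Volume}]
For $\SL_m(\R)$ and $\Sp_{2r}(\R)$, the lattices in Table \ref{tb:Answer} are the images of $\SL_m(\Z)$ and $\Sp_{2r}(\Z)$, and the theorem is in \cite{Thilmany,DHK}. For the other groups, \S\ref{sec:Formula} and Theorem \ref{thm:Min} show that the minimum is $v(G)$. They also show that every minimal lattice is a $\Gam_K$ as in that theorem.

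We first check that $\bG$ is unique. If $G$ is complex, $\bG$ is split at every place, hence split. If $G$ is real, it determines the class of $\bG$ in $H^1(k_{v_0},\bG^*)$ up to diagram automorphisms defined over $\R$. In each row of the table these are all defined over $k_0$, so we may fix this class. The classes at the places other than $v_0$ and $p$ are prescribed. Reciprocity then determines the class at $p$, since there is only one place of $\ell_0$ above $p$. For $\PU(2,2)$, the two choices of $v_0$ are Galois conjugate.

Next, each $K_v$ is determined up to conjugacy in $\bG(k_v)$, with one exception. At $p$ this follows from Lemmas \ref{lem:One} and \ref{lem:Local}. Elsewhere, the adjoint group is transitive on standard vertices unless it is a ramified form of $A_r$ with $r$ even. That group has two types of special vertex, which no automorphism exchanges \cite{Tits}. This occurs only for $\PU(a,b)$ with $a+b$ odd, at the prime $3$. Since $h=1$, we have
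\begin{equation}\label{eq:One}
\bG(\A_f)=\bigl(\bG(k_0)\cap G_\infty^\circ\bigr)K.
\end{equation}
So locally conjugate choices of $K$ give conjugate lattices.

The two lattices in the exceptional case are inequivalent. Indeed, an automorphism of $G$ carrying one to the other would be defined over $\Q$, by Zariski density. By strong approximation each lattice fixes a single vertex of the building at $3$, so the automorphism would match the two vertices.

Finally, $\Gam_K$ is nonuniform exactly when $\bG$ is isotropic. For $\PU(2,2)$, the group $\bG$ is compact at one real place, hence anisotropic. If $G$ is complex, $\bG$ is split. In the other cases $k_0=\Q$, and a type of parabolic subgroup is defined over $\Q$ once it is defined over every completion \cite{Harder}. So it suffices to find a proper type common to $\R$ and $\Q_p$. For the classical groups, take the stabilizer of a line, isotropic if there is a form. The real and $2$-adic forms in the last row of Table \ref{tb:Answer} have the same Tits index.
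\end{proof}

\begin{prop}\label{prop:Normalizer}
The normalizer of a minimal lattice meets every component of $\Aut(G)$.
\end{prop}

\begin{proof}
If $G$ is complex, the lattice is the group of integral points of the adjoint Chevalley group over $\Q(\sqrt{-3})$. It is preserved by the diagram automorphisms and by complex conjugation.

Let $G$ be real. By real approximation, $\bG(k_0)$ meets every component of $\bG(k_{v_0})$. A diagram automorphism induced by an automorphism of $G$ fixes the class of $\bG$ at $v_0$. By the uniqueness just proved, it fixes the class in $H^1(k_0,\bG^*)$, so it lifts to a $k_0$-automorphism of $\bG$. Thus every component of $\Aut(G)$ contains a $k_0$-automorphism $\phi$. The group $\phi(K)$ is conjugate to $K$ in $\bG(\A_f)$. By \eqref{eq:One}, we can change $\phi$ within its component so that $\phi(K)=K$. Then $\phi$ normalizes $\Gam_K$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:Isom} and \ref{thm:Fourfold}]
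Lemma \ref{lem:Isom} with $G'=\Isom(X)$, together with Proposition \ref{prop:Normalizer}, gives the inequality in Theorem \ref{thm:Isom} and its equality case. Equality is attained by any torsion-free normal subgroup of finite index in the normalizer. Such subgroups exist by Selberg's lemma.

For $G=\PU(2,2)$, the compact dual is the Grassmannian of planes in $\mathbb C^4$, which has Euler characteristic $6$. Since $\mu$ gives the compact form volume $1$, Hirzebruch proportionality says that $e(S)=6\vol(S)$. The group $G'$ of holomorphic automorphisms of the domain contains $G$ with index $2$. So Lemma \ref{lem:Isom} gives
\[
|\Aut(S)|\le2\cdot72000\cdot e(S)/6=24000\,e(S).
\]
The normalizer in $G'$ of the minimal lattice is cocompact. Its torsion-free normal subgroups of finite index give infinitely many projective $S$ with equality.
\end{proof}

We end with two remarks.

\begin{rems}\
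\begin{enumerate}
\item Proposition \ref{prop:Formula} also holds for arithmetic lattices in rank one, where it can be tested against known Euler characteristics. For $\PU(2,1)$ with $k=\Q(\sqrt3)$, $\ell=\Q(\zeta_{12})$ and $\lam=1$, it gives $3\cdot2^{-4}\cdot\frac16\cdot\frac19=\frac1{288}$. This is Stover's minimum \cite{Stover}. For $\PU(9,1)$ with $k=\Q$, $\ell=\Q(\sqrt{-3})$ and $\lam=1$, it gives the absolute value $809/5746705367040$ found in \cite{ES}.

\item Together with \cite{EK}, Theorem \ref{thm:Volume} solves Siegel's problem for every noncompact connected adjoint simple Lie group not locally isomorphic to $\SO(m,1)$ or $\SU(m,1)$. In those two families arithmeticity can fail, and our method says nothing about nonarithmetic lattices.
\end{enumerate}
\end{rems}

\end{document}
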